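\documentclass[11pt,a4paper]{article}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hh}{\mathbb H}
\newcommand{\Oo}{\mathbb O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\p}{\mathfrak p}
\newcommand{\s}{\mathsf s}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Top}{\operatorname{Top}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Imag}{\operatorname{Im}}
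\title{\bfseries Positive sectional curvature on homotopy spheres\\ of dimensions 14, 16, 17 and 18}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a homotopy sphere of dimension $14$, $16$, $17$ or $18$ admits positive sectional curvature if and only if its real Dirac index vanishes. Together with earlier work, this decides the existence problem in all dimensions from $5$ to $18$ except $11$ and $15$. We also construct such metrics on the Kervaire spheres of dimensions $17$ and $21$, and on every homotopy $n$-sphere whose order has no prime factor at most $(n+3)/2$. The proof has two new geometric parts. One twists the octonionic Hopf fibration. The other turns paths of positively curved metrics into closed manifolds, and so allows connected sums and families. It also produces exotic spheres with $\sec\ge1$ and diameter arbitrarily close to $\pi$, which converge without collapse to a limit of standard spheres.
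\end{abstract}

\section{Introduction}
This paper concerns the smooth structures on a sphere that carry positive sectional curvature. Let $\Theta_n$, $n\ge5$, be the group of oriented homotopy $n$-spheres. The real Dirac index $\alpha:\Theta_n\to KO_n$ obstructs positive scalar curvature \cite{Hitchin}, and it is the only obstruction to that condition \cite{Stolz}. One may ask whether it is also the only obstruction to $\sec>0$.

He, Liu and Yau \cite{HLY} showed that this is so in dimension seven, by gluing two quotient disks. Deng, Hu and Zhang \cite{DHZ} extended their method to arbitrary orthogonal representations of $S^3$. Complete answers followed in dimensions eight and ten, by Galaz-Garc\'ia \cite{GG1}; in dimension nine, by Chen, Deng, Ni and Zhang \cite{CDNZ} and by He, Liu and Yau \cite{HLY9}; and in dimension thirteen, by Chen, Deng and Ni \cite{CDN}.

There are partial results for $n\equiv3\pmod4$. They include half of $\Theta_{11}$ \cite{DHZ}, a family in dimension fifteen \cite{CDZ}, and an exotic example whenever $n\not\equiv255\pmod{256}$ or $n<2^{16}$ \cite{GG2}. Liu, Liu and Yau \cite{LLY} strengthened these results to strongly positive curvature and added examples in dimensions $15$ and $23$. Each of these metrics is built from one action of $S^3$.

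We begin with the Kervaire spheres. Write $\Sigma_K^{4k+1}$ for the boundary of the plumbing of two tangent disk bundles of $S^{2k+1}$. After dimension nine, the next two exotic ones have dimensions $17$ and $21$.

\begin{theorem}[The next two Kervaire spheres]\label{thm:kervaire}
Both $\Sigma_K^{17}$ and $\Sigma_K^{21}$ admit metrics of positive sectional curvature.
\end{theorem}

Our main result extends the classification of \cite[Theorem 1.2]{CDNZ}.

\begin{theorem}[Classification]\label{thm:class}
Let $5\le n\le18$ and $n\ne11,15$. A homotopy $n$-sphere admits positive sectional curvature if and only if its real Dirac index vanishes. If the index is nonzero, it admits no metric with $\sec\ge0$.
\end{theorem}

The new cases are $n=14,16,17,18$. The next result has no restriction on the dimension.

\begin{theorem}[Large primes]\label{thm:primes}
Let $n\ge5$. Every homotopy $n$-sphere whose order in $\Theta_n$ has no prime factor at most $(n+3)/2$ admits positive sectional curvature. In particular, there is a positively curved exotic sphere in every dimension $n\equiv3\pmod4$ with $n\ge7$.
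\end{theorem}

Thus whole Sylow subgroups are realized, and the exception in \cite{GG2} is removed. In several dimensions we can also prescribe the approximate shape of the metric.

\begin{theorem}[Almost maximal diameter]\label{thm:diam}
Let $\Sigma$ be $\Sigma_K^{21}$, or a homotopy sphere of dimension $7,8,9,14,17$ or $18$ with $\alpha(\Sigma)=0$. For every sufficiently small $b>0$, there are metrics on $\Sigma$ with $\sec\ge1$ that converge, in the Gromov--Hausdorff sense, to the spherical suspension of the round sphere of radius $b$ and dimension $\dim\Sigma-1$. Their diameters tend to $\pi$.
\end{theorem}

The standard sphere has the same limit. Hence ``homeomorphic'' cannot be replaced by ``diffeomorphic'' in the diameter sphere theorem \cite{GS} or in Perelman's stability theorem \cite{Kap}; see \cite{GW} for background.

We do not prove that $\alpha=0$ is sufficient in all dimensions. In particular, we obtain no metric on a generator of $bP_{12}$ or $bP_{16}$, or on $\Sigma_K^{25}$.

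The proof rests on a subgroup $\Theta_n^+\subset\Theta_n$. It consists of the twisted spheres whose attaching map preserves the component of the round metric among positively curved metrics. Its members satisfy Theorem~\ref{thm:diam}. It is closed under the action of the image of $J$, and under a more general construction with families. A family of eight-dimensional twists gives the exotic fourteen-sphere. Twists of the octonionic Hopf fibration give the remaining generators.

The use of small fibers with a concave radius, closed off by a long thin cap, is due to \cite{HLY}. Connections with structure group $\SO(4)$ and invariant transition maps appear in \cite{CDNZ,HLY9,LLY}, and we take the curvature components from there. Our neck is a sectional-curvature version of the passage from isotopy to concordance for scalar and Ricci curvature \cite{GL,Perelman}. On the topological side, the family construction generalizes the Bredon pairing \cite{Bredon}. The relation between plumbings and Toda brackets goes back to Frank \cite{Frank}. The filling in Section~\ref{sec:primes} is modeled on those of \cite{DHZ,GG2}.

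Section~\ref{sec:types} collects the classical topology. Sections~\ref{sec:families}--\ref{sec:primes} describe the smooth models. Sections~\ref{sec:curv} and~\ref{sec:twist} construct the metrics, and Section~\ref{sec:neck} supplies the necks and finishes the proofs.

\paragraph{Notation.}
The unit round metric on any sphere is $g_0$, and $S^3\subset\Hh$ is the group of unit quaternions. For an orientation-preserving diffeomorphism $\varphi$ of $S^{n-1}$, put $\Sigma_\varphi=D^n\cup_\varphi D^n$. Then $\Sigma_{\varphi\varphi'}=\Sigma_\varphi+\Sigma_{\varphi'}$. A metric is \emph{positive} if $\sec>0$, and $\K(X,Y)=\sec(X,Y)\,|X\wedge Y|^2$. We write $x_-=\max(-x,0)$.

\section{Homotopy spheres and the index obstruction}\label{sec:types}
\subsection{The smooth types}
The Kervaire--Milnor homomorphism $\p:\Theta_n\to\coker J_n$ has kernel $bP_{n+1}$. We have
\[
\Theta_{14}\cong\Theta_{16}\cong\Z/2,\qquad |\Theta_{17}|=|\Theta_{18}|=16,\qquad bP_{18}\cong bP_{22}\cong\Z/2;
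\]
see \cite{KM,Browder69}. The index vanishes for $n=14,16$ and maps onto $\Z/2$ for $n=9,17,18$ \cite{Hitchin}.

Smoothing theory identifies $\Theta_n$ with $\pi_n(\Top/O)$. The map $\iota:SG\to G/O$ embeds $\coker J_n$ in $\pi_n(G/O)$. Under these identifications $\Top/O\to G/O$ induces $\p$, up to sign. The space $G/O$ is an infinite loop space. For these facts see \cite{KS,MM}.

We use the following two-primary results of Toda \cite[Chapters V, X, XII and XIV]{Toda}.
\begin{enumerate}
\item[(T1)] The groups $\coker J_8$ and $\coker J_{15}=\pi_{15}(G/O)$ have order two, with generators $\epsilon$ and $\eta\kappa$. Also $\eta\epsilon\notin\im J$, $\pi_5^s=\pi_{12}^s=0$, and $\pi_{14}^s=\Z/2\{\sigma^2\}\oplus\Z/2\{\kappa\}$.
\item[(T2)] The class $\eta^*$ is nonzero in $\coker J_{16}$. The classes $\eta\eta^*$ and $\nu\kappa$ are independent in $\coker J_{17}$. The class $\nu^*$ has order eight in $\coker J_{18}$.
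\item[(T3)] $2\nu\in\langle\eta,2,\eta\rangle$, $\ \eta\kappa\in\langle\epsilon,2,\nu^2\rangle$, $\ \eta^*\in\langle\sigma,2\sigma,\eta\rangle$, $\ \pm\nu^*\in\langle\sigma,2\sigma,\nu\rangle$.
\item[(T4)] $\eta^3=4\nu$ and $2\nu^2=\eta\nu=\nu\sigma=\nu\epsilon=\sigma\epsilon=\eta\sigma^2=0$. For $(j,a)=(1,\eta),(2,\eta^2),(3,\nu)$, the indeterminacy $\sigma\pi^s_{8+j}+a\pi^s_{15}$ of $\langle\sigma,2\sigma,a\rangle$ lies in $\im J$.
\end{enumerate}

\subsection{The obstruction}
\begin{proposition}\label{prop:obstruction}
A homotopy sphere with $\alpha\ne0$ has no metric with $\sec\ge0$.
\end{proposition}
\begin{proof}
We recall the argument of \cite[Proposition 2.1]{CDNZ}. Such a metric would have a nonzero harmonic spinor. The Lichnerowicz formula would make the spinor parallel and the scalar curvature zero. The metric would then be flat, which is impossible on a closed simply connected manifold.
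\end{proof}

\subsection{The classes to be realized}
The table lists generators of $\ker\alpha$ and the models used for them.
\begin{center}\small
\begin{tabular}{@{}ccll@{}}
\toprule
$n$ & $|\ker\alpha|$ & Generator & Model\\
\midrule
$14$ & $2$ & $\kappa$ & Family over $S^2\times S^2\times S^2$; Proposition~\ref{prop:kappa}\\
$16$ & $2$ & $\eta^*$ & Octonionic twist; Proposition~\ref{prop:bracket}\\
$17$ & $8$ & $\Sigma_K^{17}$, $\eta\eta^*$ & Octonionic twists; Propositions~\ref{prop:kerv} and~\ref{prop:bracket}\\
 & & $\nu\kappa$ & Family over $S^3$; Corollary~\ref{cor:J}\\
$18$ & $8$ & $\nu^*$ & Octonionic twist; Proposition~\ref{prop:bracket}\\
\bottomrule
\end{tabular}
\end{center}

\section{Sphere bundles and families of twists}\label{sec:families}
\subsection{Closing a sphere bundle}
Let $E\to\R^k$, $k\ge1$, be a smooth oriented $S^m$-bundle, identified with the product bundle outside a compact set. For a large disk $D^k$, the manifold
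\[
\Sigma(E)=E|_{D^k}\cup(S^{k-1}\times D^{m+1})
\]
is a homotopy $(k+m)$-sphere. Write $\R^k=\R^{k-1}\times\R$. Closing $E$ over each line gives an $S^{m+1}$-bundle $E'$ over $\R^{k-1}$. For $k=1$ this is $\Sigma(E)$ itself. For $k\ge2$, the decomposition of $\partial(D^{k-1}\times D^1)$ into its faces gives
\begin{equation}\label{eq:close}
\Sigma(E')=\Sigma(E).
\end{equation}

Call $E$ \emph{positive} if it has a smooth fiberwise positive metric that equals $g_0$ outside a compact set. Define
\[
\Theta_n^+=\{\Sigma(E):E\text{ is a positive $S^{n-1}$-bundle over }\R\}.
\]
Trivializing $E$ from one end shows that $\Theta_n^+$ consists of the $\Sigma_\varphi$ for which $g_0$ and $\varphi^*g_0$ are joined by a path of positive metrics. Such diffeomorphisms are closed under composition, and $\Theta_n$ is finite. Hence \emph{$\Theta_n^+$ is a subgroup}. Theorem~\ref{thm:neck} will show that it contains $\Sigma(E)$ for every positive $E$, and that its members have positive metrics.

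\subsection{Families over a hypersurface}
Let a compact connected Lie group $\Gamma$ act orthogonally on $W=\R^m$, and hence on $S^m=S(\R\oplus W)=W\cup\{\infty\}$. Let $\varphi$ be an equivariant diffeomorphism of $W$ with compact support. Call it \emph{$\Gamma$-positive} if $g_0$ and $\varphi^*g_0$ are joined by a path of $\Gamma$-invariant positive metrics on $S^m$.

Cut $\R\oplus W$ along $W$ and reglue by $\varphi$. The Alexander isotopy $y\mapsto s\varphi(y/s)$ is equivariant. It identifies the result with an invariant smooth structure on $\R\oplus W$, standard outside a compact set. Applied fiberwise, this gives a smoothing of every associated vector bundle over a closed manifold. The classifying map of that smoothing is determined by the vertical tangent bundle and its topological identification with the linear one. It is therefore natural under pullback. We obtain a map
\begin{equation}\label{eq:u}
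u:T=\Th(\R\oplus W\to B\Gamma)\longrightarrow\Top/O,\qquad u|_{S^{m+1}}=\Sigma_\varphi.
\end{equation}

\begin{proposition}\label{prop:family}
Let $\varphi$ be $\Gamma$-positive. Let $Q$ be a principal $\Gamma$-bundle over a closed connected hypersurface $M\subset\R^{j+1}$, with an orthogonal trivialization of $Q\times_\Gamma(\R\oplus W)$. Then there is a positive bundle $E$ with $\Sigma(E)=u_*x$, where $x\in\pi_{j+m+1}(T)$ is a Pontryagin--Thom class of $M\to B\Gamma$.
\end{proposition}
\begin{proof}
The trivialization identifies $M\times S^m$ with $Q\times_\Gamma S^m$. Invariant metrics and equivariant diffeomorphisms of $S^m$ thus define fiberwise objects on $M\times S^m$. Choose a collar $M\times[0,1]\subset\R^{j+1}$. Over it use the given path of metrics, and elsewhere use $g_0$. Cut along $M\times\{1\}\times S^m$ and reglue by $\varphi$. The metrics match, and the result is a positive bundle $E$.

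The sphere $\Sigma(E)$ arises from the standard sphere by changing the smooth structure in the open set $Q\times_\Gamma(\R\oplus W)$. Here $\R$ is the collar direction. This set is a tubular neighborhood of a copy of $M$. Let $x$ be the collapse onto its Thom space, followed by the map to $T$. The new smoothing is classified by $u\circ x$.
\end{proof}

\begin{corollary}\label{cor:J}
For $\Sigma\in\Theta_n^+$ and $h\in\pi_j\SO(n)$, there is a positive bundle $E$ with $\p(\Sigma(E))=\pm\p(\Sigma)J(h)$.
\end{corollary}
\begin{proof}
After an isotopy, the attaching map of $\Sigma$ has compact support in $\R^{n-1}$. Take $\Gamma=1$, $M=S^j$, and the trivialization $h$. The stable normal framing of $M$ is the standard one twisted by $h$. So $x$ stabilizes to $\pm J(h)$.
\end{proof}

\section{A family model for the exotic fourteen-sphere}\label{sec:kappa}
\subsection{The symmetry of the eight-dimensional twist}
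Let $\Gamma=U(2)=(S^3\times S^1)/\{\pm1\}$ act on $W=\Hh\oplus\Imag\Hh$ by
\[
(q,z)(y_1,y_2)=(qy_1z,\,qy_2q^{-1}).
\]
Thus $W=\C^2\oplus\su(2)$. Choose a smooth function $\vartheta$ that equals $\pi$ near $0$ and vanishes on $[1,\infty)$. Put
\[
\beta(y_1,y_2)=\Bigl[\cos\vartheta(|y_1|)+\sin\vartheta(|y_1|)\frac{y_1i\bar y_1}{|y_1|^2},\ \cos\vartheta(|y_2|)+\sin\vartheta(|y_2|)\frac{y_2}{|y_2|}\Bigr],
\]
where the bracket is the commutator in $S^3$. This map is smooth, equals $1$ near $0$ and $\infty$, and satisfies $\beta((q,z)y)=q\beta(y)q^{-1}$. Hence $\varphi(y)=\beta(y)\cdot y$ is $\Gamma$-equivariant. Speran\c ca \cite{Speranca} showed that $\Sigma_\varphi$ is the exotic eight-sphere; see also \cite[Section 4.2]{CDNZ}. So $\p(\Sigma_\varphi)=\epsilon$. Theorem~\ref{thm:twist}(a), whose proof is independent of this section, shows that $\varphi$ is $\Gamma$-positive.

\subsection{The family}
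Let $M=S^2\times S^2\times S^2$, embedded as a hypersurface in $\R^7$. Let $L$ be the line bundle whose Chern class $l$ is the sum of the three standard generators, so that $l^3=6$. Every even integer is the third Chern number of a rank-three bundle on $S^6$. Pulling back by a degree-one map gives a bundle $F$ on $M$ with $c(F)=1+l^3$.

The Euler class of $F\otimes L^{-1}$ is $l^3-l^3=0$. Therefore $F\otimes L^{-1}=\C\oplus\xi$, with $c_1(\xi)=-3l$ and $c_2(\xi)=3l^2$. In particular,
\begin{equation}\label{eq:chern}
c_1^3[M]=-162,\qquad c_1c_2[M]=-54.
\end{equation}
Moreover $\R\oplus\xi\oplus\su(\xi)=\su(F)$ is pulled back from $S^6$. It is trivial because $\pi_5\SO(8)=0$. Proposition~\ref{prop:family} now gives a positive bundle $E$ over $\R^7$ with $\Sigma(E)=u_*x$.

\begin{proposition}\label{prop:kappa}
The sphere $\Sigma(E)$ is the exotic fourteen-sphere, and $\nu\,\p(\Sigma(E))=\nu\kappa$.
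\end{proposition}
\begin{proof}
Let $\bar u:T\to G/O$ be induced by $u$. We show that $\bar u_*(x\eta)\ne0$ in $\pi_{15}(G/O)=\Z/2$. Since $\bar u$ extends to a map of spectra, we may work stably and at the prime two.

\emph{Cells.} Give $BU(2)$ the four-skeleton $\C P^2\vee\Hh P^1$, and six-cells dual to $c_1^3$ and $c_1c_2$. The bundle $\R\oplus W$ is spin, so $T^{10}=S^8\vee S^{10}$. Let $e_1,e_2$ be the twelve-cells of $T$ coming from $\C P^2$ and $\Hh P^1$. Over $\Hh P^1$ the bundle is $\pm3$ times a generator of $\pi_4BO$. Thus $S^8\cup e_2$ is a subcomplex with attaching map $\pm3\nu$. If $U$ is the Thom class, then $Sq^2(Uc_1^2)=0$ and $Sq^2(Uc_2)=Uc_1c_2$. Hence
\[
T^{14}/T^{10}\simeq S^{12}_1\vee S^{14}\vee(S^{12}_2\cup_\eta e^{14}).
\]

\emph{The class $x\eta$.} By \eqref{eq:chern}, $x$ has even degree on both fourteen-cells. So $x\eta$ comes from some $z\in\pi_{15}^s(T^{12})$. Let $z_1,z_2\in\pi_3^s$ be the components of $z$ on $e_1,e_2$. The component of $x$ on $S_1^{12}$ is a multiple of $\eta^2$, so $z_1\equiv0\pmod{4\nu}$. The degree of $x$ on $e^{14}$ is twice an odd number. The relation $2\nu\in\langle\eta,2,\eta\rangle$ then gives $z_2\equiv2\nu\pmod{4\nu}$.

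The attaching map of each $e_i$ lies in $\pi_3^s\oplus\pi_1^s$, which is annihilated by $2\nu$. Choose $y_i\in\pi_{15}^s(T^{12})$ with component $2\nu$ on $e_i$ and zero on the other twelve-cell. We may take $y_2$ to be an unstable class of $S^8\cup e_2$. Then
\[
z=2k_1y_1+(2k_2+1)y_2+z_0,\qquad z_0\in\pi_{15}^s(S^8\vee S^{10})=\pi_7^s.
\]
The target has order two and $\epsilon\sigma=0$. Therefore $\bar u_*z=\bar u_*y_2$.

\emph{The bracket.} Since $\epsilon\nu=0$, the class $\epsilon$ extends to $u':S^8\cup e_2\to SG$. The maps $\bar u$ and $\iota u'$ differ on this complex by some $g\in\pi_{12}(G/O)$. Their values on $y_2$ differ by $g\circ2\nu=0$. Up to an odd factor, $u'_*y_2$ lies in $\langle\epsilon,\nu,2\nu\rangle$. Now
\[
\langle\epsilon,\nu,2\nu\rangle\subset\langle\epsilon,2\nu,\nu\rangle\supset\langle\epsilon,2,\nu^2\rangle\ni\eta\kappa,
\]
and the middle bracket has indeterminacy $\epsilon\pi_7^s+\nu\pi_{12}^s=0$. So $\bar u_*(x\eta)=\iota_*(\eta\kappa)\ne0$.

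It follows that $\p(\Sigma(E))$ is $\kappa$ or $\kappa+\sigma^2$. Both assertions follow, because $\nu\sigma=0$.
\end{proof}

\section{Octonionic models}\label{sec:oct}
Let $\gamma\to S^8$ be the octonionic Hopf bundle, so that $S(\gamma)=S(\Oo^2)=S^{15}$. Fix $j\ge1$ and $\theta\in\pi_{8+j}B\SO(8)$. Pull $\gamma$ back to $S^8\times\R^j$ and change it by $\theta$ inside a small disk $D^{8+j}$. Call the result $\gamma_\theta$. Then $S(\gamma_\theta)\to\R^j$ is an $S^{15}$-bundle as in Section~\ref{sec:families}. Put
\[
\Sigma(\theta)=\Sigma(S(\gamma_\theta))\in\Theta_{15+j}.
\]
For $j\le6$ we identify $\pi_{8+j}(S^8)$ with $\pi_j^s$.

\subsection{Normal invariants}
\begin{proposition}\label{prop:bracket}
For $a=\eta,\eta^2,\nu$, the class $\p(\Sigma(a^*TS^8))$ is an odd multiple of $\eta^*,\eta\eta^*,\nu^*$, respectively.
\end{proposition}
\begin{proof}
Put $\theta=a^*TS^8$ and $r=8+j$. The sphere $\Sigma(\theta)$ is obtained from the standard sphere by regluing a tube $S^7\times D^r$ with the clutching map of $\theta$. The core of the tube is an unknotted Hopf fiber. Its framing is given by octonion multiplication, which generates $\pi_7\SO$.

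Attach an $8$-handle to $D^{8+r}$ along this tube. Then attach an $r$-handle along the belt sphere, with framing twisted by $\theta$. The result is a plumbing $Y\simeq S^8\vee S^r$ with boundary $\Sigma(\theta)$. Its stable normal bundle is a generator on $S^8$ and is trivial on $S^r$.

Collapse $Y$ onto the Thom space of the normal bundle $\theta$ of $S^r$, and apply $a$. This gives a map
\[
\Phi:(Y,\partial Y)\longrightarrow(\Th(TS^8),*),\qquad \Th(TS^8)\simeq S^8\cup_{[\iota_8,\iota_8]}e^{16}=:B.
\]
It has degree $\pm1$ on $S^8$. On $S^r$ it is $\pm2a$, because $\chi(S^8)=2$.

The space $B$ is the quotient of $S^8\times S^8$ that folds the two axes together. Whitney sum therefore extends a generator of $\pi_8BO$ to a stable bundle $\omega$ on $B$. The group $\pi_rBO$ is killed by two for $r=9,10,11$. So, for the right choice of generator, $\Phi^*\omega$ is the stable normal bundle of $Y$.

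Let $X=S^0\cup_\sigma e^8\cup e^{16}$ be the Thom spectrum of $\omega$; here $\sigma$ is a generator of $\pi_7^s$. The fold map gives a map $(S^0\cup_\sigma e^8)^{\wedge2}\to X$ of degree one on the top cell. Hence $X/S^0=S^8\cup_{2\sigma}e^{16}$.

The pair $(Y,\Phi)$ defines a class $[Y]\in\pi_{16+j}(X/S^0)$. Its boundary in $\pi_{15+j}^s$ is the class of $\Sigma(\theta)$ with some framing. Its projection to the top cell is represented by the preimage of a point of the zero section, namely $N=a^{-1}(\mathrm{pt})\subset S^r$. We may assume that $N$ lies in a disk. Its framing differs from the one defining $a$ by maps $N\to\SO$ that factor through $\Omega B$ or $\Omega S^8$. These spaces are $6$-connected and $\dim N\le3$. So the projection is $\pm a$.

By the definition of the Toda bracket, the boundary of $[Y]$ lies in $\pm\langle\sigma,2\sigma,a\rangle$. Now apply (T3) and (T4), noting that $\langle\sigma,2\sigma,\eta\rangle\eta\subset\langle\sigma,2\sigma,\eta^2\rangle$.
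\end{proof}

\subsection{The Kervaire spheres}
\begin{proposition}\label{prop:kerv}
If $(j,a)=(2,\eta^2)$ or $(6,\nu^2)$, then $\Sigma(a^*\gamma)=\Sigma_K^{15+j}$.
\end{proposition}
\begin{proof}
We compare two homotopy smoothings of a punctured product, as in \cite{Brumfiel}. Let $g:S^8\times S^j\to S^8$ be the projection, changed by $a$ in a small disk. Then $\gamma_{a^*\gamma}$ is the restriction of $g^*\gamma$. Choose a disk $D^j\subset S^j$ about $\infty$ over which $g$ is the projection. Set
\[
Z=D(g^*\gamma)\cup(D^{16}\times D^j),\qquad X_0=(D(\gamma)\times S^j)\cup(D^{16}\times D^j).
\]
Then $\partial Z=\Sigma(a^*\gamma)$, and $X_0$ is $\Oo P^2\times S^j$ with an open disk removed. The map $\hat g=(g,\mathrm{pr}_2)$ is a self-equivalence of $S^8\times S^j$. The bundle map over $\hat g$ extends by the identity to a homotopy equivalence of pairs $h:Z\to X_0$.

Let $N$ be $S^1\times S^1$ or $S^3\times S^3$, with its Lie framing. It represents $a$ and has Kervaire invariant one. Let $f:N\to S^j$ be the degree-one normal map. We claim that $h$ has the same normal invariant in $[X_0,G/O]$ as $\mathrm{id}\times f:\Oo P^2\times N\to\Oo P^2\times S^j$.

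We have $X_0\simeq(S^8\times S^j)\cup_{S^8}\Oo P^2$, and $S^8$ is a retract of $S^8\times S^j$. By Mayer--Vietoris, it suffices to compare the restrictions to the two pieces. On $\Oo P^2$ both are trivial. On $S^8\times S^j$ they are represented by $\hat g$ and by $\mathrm{id}\times f:S^8\times N\to S^8\times S^j$. These maps define elements of
\[
\Omega^{\mathrm{fr}}_{8+j}(S^8\times S^j)=\Z\oplus\pi_j^s\oplus\pi_8^s\oplus\pi_{8+j}^s.
\]
The coordinates are the degree, the preimages of $\mathrm{pt}\times S^j$ and $S^8\times\mathrm{pt}$, and the class of the source. Both maps have coordinates $(1,a,0,0)$. So they are normally cobordant, and the claim follows.

By the product formula \cite[Chapter III]{Browder}, the surgery obstruction of $\mathrm{id}\times f$ on $\Oo P^2\times S^j$ is $\chi(\Oo P^2)\cdot1=1\in\Z/2$. By the $\pi$--$\pi$ theorem \cite{Wall}, its restriction over $X_0$ is normally cobordant to a homotopy equivalence $Z'\to X_0$. The same theorem shows that the normal invariant determines $Z'$ up to diffeomorphism, so $Z'\cong Z$. The remaining normal map over the disk carries the whole obstruction. Thus $\partial Z'$ bounds a framed manifold of Kervaire invariant one.
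\end{proof}

\section{Invariant twists in dimension $4m-1$}\label{sec:primes}
Let $m=k+1\ge3$. Let $S^3$ act on $W=\Imag\Hh\oplus\Hh^k$ by conjugation and left multiplication. For a smooth invariant map $c:S(W)\to S^3$, let $\Sigma_c$ be the twisted sphere of $y\mapsto c(y)\cdot y$. Invariance gives $\Sigma_{c^i}=i\Sigma_c$.

\begin{proposition}\label{prop:sylow}
There is a map $c$ such that, for every prime $p>2m+1$, the $p$-component of $\Sigma_c$ generates the Sylow $p$-subgroup of $\Theta_{4m-1}$.
\end{proposition}
\begin{proof}
\emph{The map.} In this proof $\gamma$ is the tautological quaternionic line bundle and $\Ad$ is its adjoint bundle. The space $S(W)/S^3$ is the Thom space of $\Ad\to\Hh P^{k-1}$. It has cells in dimensions $3,7,\dots,4k-1$. We extend the identity of $S^3$ cell by cell, passing to a pointwise power to kill each obstruction. The obstructions lie in the finite groups $\pi_{4i+2}(S^3)$, $1\le i\le k-1$. Recall that $\pi_l(S^3)$, $l>3$, has $p$-torsion only if $l\ge2p$. We obtain a map $c$ whose degree $d\ne0$ on the bottom cell has no prime factor above $2k-1$. Make $c$ smooth and equal to $1$ near the singular orbit.

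\emph{The filling.} Write $S(W\oplus\R)=(S(\Hh^k)\times D^4)\cup(D(\Hh^k)\times S^3)$. The first piece is the sphere bundle of $\gamma$ over $B_0=D(\Ad\oplus\R)\to\Hh P^{k-1}$. Let $B=B_0\cup B_\infty$ be the double of $B_0$. Let $\lambda$ be the quaternionic line bundle on $B$ obtained by clutching with $c$ along $D(\Ad)\subset B_0$. It is trivial on $B_\infty$. Twisting by $c$ replaces the first piece by $S(\xi)|_{B_0}$, where $\xi=\Hom_\Hh(\lambda,\gamma)$.

Attach $D(\Hh^k)\times D^4$ to $D(\xi)$ along $S(\xi)|_{B_\infty}=S(\Hh^k)\times D^4$. The result $Z$ has boundary $\Sigma_c$. The handle and $D(\xi)|_{B_\infty}$ together form the disk bundle of $\Ad\oplus\R$ over a copy $P$ of $\Hh P^k$. So $Z\simeq B\cup P$, where $B$ and $P$ meet transversally in $\Hh P^{k-1}$.

Both $\gamma$ and $\lambda$ extend to $Z$, and $H^*(Z)$ injects into $H^*(B)\oplus H^*(P)$. Stably $T\Hh P^l\oplus\Ad=(l+1)\gamma$. Hence $TZ$ has the Pontryagin classes of $k\gamma\oplus\xi$.

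\emph{Characteristic numbers.} Let $\widehat Z$ be $Z$ with a cone on its boundary. Put $x=-c_2(\gamma)=z^2$ and $s=-c_2(\lambda)=z'^2$. Restriction to $B$ and $P$ shows that $s$ is $\pm d$ times the dual of $P$, and that $x-s$ is $\pm$ the dual of $B$. Since $s|_P=0$ and $x^k|_B=0$,
\begin{equation}\label{eq:numbers}
s^2=0,\qquad sx^k[\widehat Z]=\pm d,\qquad (x-s)x^k[\widehat Z]=0.
\end{equation}
The signature of $Z$ is zero. Indeed, the middle cohomology either vanishes or has rank two with the isotropic vector $sx^{m/2-1}$.

The Pontryagin roots of $\xi$ are $z\pm z'$. Modulo $s^2$, the $L$-class of $k\gamma\oplus\xi$ is
\[
(z\coth z)^{2k}(x-s)\coth(z+z')\coth(z-z')
=(z\coth z)^{2k}(x-s)\Bigl(\coth^2z+s\,\frac{\cosh2z}{\sinh^4z}\Bigr).
\]
By \eqref{eq:numbers}, the first summand contributes zero in the top degree. For the second, substitute $t=\tanh z$. The formal $L$-number is
\begin{equation}\label{eq:L}
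\begin{split}
\pm d\operatorname*{Res}_{z=0}\frac{z\coth^{2k}z\,\cosh2z}{\sinh^4z}\,dz
&=\pm d\operatorname*{Res}_{t=0}\frac{(1+t^2)\operatorname{artanh}t}{t^{2k+4}}\,dt\\
&=\pm d\Bigl(\frac1{2k+3}+\frac1{2k+1}\Bigr)=\pm\frac{4md}{4m^2-1}.
\end{split}
\end{equation}

\emph{Reduction modulo $p$.} Let $p>2m+1$ divide $|\Theta_{4m-1}|$. Since $2p-3>4m-1$, the group $\pi^s_{4m-1}$ has no $p$-torsion. So the Sylow $p$-subgroup lies in the cyclic group $bP_{4m}$. The odd part of $|bP_{4m}|$ is that of $(2^{2m-1}-1)\operatorname{num}(B_m/m)$, where $B_m$ is the $m$th nonzero even-index Bernoulli number \cite{KM}. The coefficient of $p_m$ in $L_m$ is $s_m=2^{2m}(2^{2m-1}-1)|B_m|/(2m)!$. Thus $s_m\in p\Z_{(p)}$.

Suppose that the $p$-component of $\Sigma_c$ is not a generator. Then, for some $q$ prime to $p$, the sphere $q\Sigma_c$ bounds a parallelizable manifold whose signature is divisible by $p$. Glue that manifold to the boundary connected sum of $q$ copies of $Z$. The resulting closed smooth manifold has signature divisible by $p$. By the signature theorem, this signature is $q$ times \eqref{eq:L}, plus an integer multiple of $s_m$. But \eqref{eq:L} is a unit in $\Z_{(p)}$. This is a contradiction.
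\end{proof}

\section{Curvature of a sphere bundle metric}\label{sec:curv}
Consider the unit sphere bundle of a Euclidean vector bundle with a metric connection over $(B,h)$. Let $\s$ be the unit round metric on the fibers. For a function $w>0$ on $B$, put
\[
g_w=h+w^{-1}\s.
\]
Let $L(X,Y)$ be $-\frac12$ times the curvature of the connection, viewed as a Killing field on the fiber. Put $S(X,Y,U,V)=\s(\nabla_UL(X,Y),V)$. This is skew in each pair. Norms of vertical vectors are taken with $\s$.

Write $u=w^{-1/2}$. In a $g_w$-orthonormal frame with horizontal indices $i,j,k,l$ and vertical indices $a,b,c,d$, the curvature components are
\begin{equation}\label{eq:blocks}
\begin{aligned}
R_{ijkl}&=R^h_{ijkl}+u^2\bigl(\langle L_{il},L_{jk}\rangle-\langle L_{ik},L_{jl}\rangle-2\langle L_{ij},L_{kl}\rangle\bigr),\\
R_{ijka}&=u_jL^a_{ik}-u_iL^a_{jk}+2u_kL^a_{ij}+uP^a_{ijk},\\
R_{ijab}&=2S_{ijab}+u^2\textstyle\sum_k(L^b_{ik}L^a_{jk}-L^a_{ik}L^b_{jk}),\\
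R_{iajb}&=-u^{-1}u_{ij}\delta_{ab}+S_{ijab}+u^2\textstyle\sum_kL^b_{ik}L^a_{jk},\\
R_{iabc}&=\textstyle\sum_ku_k(L^c_{ik}\delta_{ab}-L^b_{ik}\delta_{ac}),\\
R_{abcd}&=u^{-2}(1-|du|^2)(\delta_{ac}\delta_{bd}-\delta_{ad}\delta_{bc}).
\end{aligned}
\end{equation}
Here $R_{ijij}$ is a sectional curvature, and $P$ is linear in the covariant derivative of $L$. See \cite[Proposition 10.2]{CDNZ}, and \cite[(2.3)--(2.8)]{LLY} for fibers of any dimension.

For horizontal $X,Y$ and vertical $U,V$, set
\[
\Xi=X\otimes V-Y\otimes U,\qquad v=|U\wedge V|,\qquad D_w=dw(X)V-dw(Y)U.
\]
Let $\K_w$ be the curvature numerator of $g_w$ on the pair $X+wU$, $Y+wV$. The factor $w$ makes the dependence on the radius simple.

\begin{lemma}\label{lem:formula}
We have
\begin{equation}\label{eq:Kw}
\begin{split}
\K_w={}&\K_h(X,Y)+\mathcal Q+\mathcal T+\tfrac12(\Hess w\otimes\s)(\Xi,\Xi)+\bigl(w^3-\tfrac14|dw|^2\bigr)v^2\\
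&+6wS(X,Y,U,V)-\frac3w\Bigl|L(X,Y)+\tfrac12D_w\Bigr|^2.
\end{split}
\end{equation}
The term $\mathcal Q$ is independent of $w$ and vanishes for a flat connection. The term $\mathcal T$ vanishes if $L(\nabla w,\cdot)=0$. On a compact base,
\[
|\mathcal Q|\le C(|X\wedge Y||\Xi|+|\Xi|^2),\qquad|\mathcal T|\le C|dw||\Xi|v,
\]
where $C$ depends only on $h$ and the connection.
\end{lemma}
\begin{proof}
The vector $wU$ has orthonormal components $U/u$. Insert this in \eqref{eq:blocks}. The first line gives $\K_h-3|L(X,Y)|^2/w$. The terms with $du$ in the second line give $-3\langle L(X,Y),D_w\rangle/w$. The terms with $S$ give $4wS$ and $2wS$. For the Hessian term use
\[
-u^{-3}\Hess u=\tfrac12\Hess w-\tfrac3{4w}\,dw\otimes dw.
\]
Its last summand contributes $-3|D_w|^2/(4w)$ and completes the square. The fifth line gives $\mathcal T$, since $u^{-3}du=-dw/2$. The sixth gives the coefficient of $v^2$.

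In the remaining terms the powers of $u$ cancel, and their sum is $\mathcal Q$. To bound it, use $2|X\wedge Y|v\le|\Xi|^2$. This inequality follows on changing the pair so that $X\perp Y$.
\end{proof}

The following criterion is due to \cite{HLY} for principal bundles and to \cite{CDNZ,LLY} in this generality.

\begin{corollary}\label{cor:small}
Let $B$ be compact with $\sec_h\ge1$, and fix a compact family of connections. There is $A_0$ with the following property. If $\Hess\psi\ge A_0h$, then $g_{R+\psi}$ is positive for all these connections and all sufficiently large constants $R$.
\end{corollary}
\begin{proof}
Put $a=|X\wedge Y|$ and $\mu=|\Xi|$. With a constant $C'$ that also depends on $\psi$, formula \eqref{eq:Kw} gives
\[
\K_w\ge a^2+(\tfrac12A_0-C)\mu^2+(w^3-C')v^2-Ca\mu-Cwav-C'\mu v-\frac{C'}w(a^2+\mu^2).
\]
The three cross terms total at most $\frac12a^2+(C^2+1)\mu^2+(C^2w^2+C'^2)v^2$. Take $A_0=2(C+C^2+2)$, and then take $R$ large.
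\end{proof}

\section{Positive metrics for the twists}\label{sec:twist}
\subsection{The radial profiles}
We combine the two caps of \cite{HLY} into one smooth profile. Let $g_F=dt^2+F(t)^2g_0$, $0\le t\le\ell$, be a rotationally symmetric metric on a sphere. After rescaling to $\ell=\pi$, the profiles of positive metrics form a convex set. Hence every positive $g_F$ is joined to $g_0$ through positive rotationally symmetric metrics.

\begin{lemma}\label{lem:profile}
For $A,\Lambda\ge1$, there are a smooth metric $g_F$ and a smooth function $\psi(t)$ on the sphere such that $F=\sin t$ and $\psi=-A\cos t$ on $[0,1]$, and
\begin{equation}\label{eq:profile}
-\frac{F''}F>\frac{\Lambda^2F^2}2(\psi'')_-,\qquad \frac{1-F'^2}{F^2}>\Lambda^2F(\psi'F')_-
\end{equation}
on $[0,\ell]$, with limiting values at the endpoints.
\end{lemma}
\begin{proof}
Put $s_0=1/(2\Lambda^2A)$ and $\theta_0=\arccos s_0>1$. Choose $\delta<1/2$ with $2\Lambda^2A\delta^3<1$. On the cap $\ell-t\le\delta\theta_0$, put $F=\delta\sin((\ell-t)/\delta)$. Choose $\ell$ so that the chord from $(1,\sin1)$ to the start of the cap has slope $-s_0/2$. This slope lies between the two end slopes. We can therefore join the two pieces smoothly with $F''<0$, $F\le1$ and $F'\ge-s_0$.

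Let $\psi'$ be nondecreasing on $[0,\ell-\delta]$ and at most $A$. Let it decrease to zero on $[\ell-\delta,\ell-\delta/2]$ with $|\psi''|\le4A/\delta$, and vanish afterwards.

Outside the cap, $(\psi'')_-=0$. Where $F'<0$ there, the two sides of the second inequality are at least $3/4$ and at most $1/2$, respectively. On the cap, both left sides equal $\delta^{-2}$ and both right sides are at most $2\Lambda^2A\delta$.
\end{proof}

\subsection{The untwisted metrics}
Regard $g_F$ as a metric on $S(\R\oplus W)$ and put $\varrho=R+\psi$. We treat two cases.

In the \emph{group case}, $W$ is an orthogonal representation of $S^3$. Choose $\Lambda\ge1$ so that unit vectors of the Lie algebra act with norm at most $\Lambda$. Give $S(\R\oplus W)\times S^3$ the metric $G=g_F+\varrho^{-1}\s$ and the free isometric \emph{star action} $q(y,e)=(qy,qe)$. The map $(y,e)\mapsto e^{-1}y$ identifies the quotient with $S(\R\oplus W)$. Let $g^*$ be the quotient metric.

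In the \emph{octonionic case}, $W=\Oo^2$ and $\Lambda=1$. Away from the poles, $g_F$ is the metric $g_{w_0}$ of Section~\ref{sec:curv} for the Hopf connection, with
\[
h=dt^2+F^2g_{S^8(1/2)},\qquad w_0=F^{-2}.
\]
Put $g^*=g_{w_0+\varrho}$. There is no group action from which to obtain this metric as a quotient. The next identity takes the place of O'Neill's formula.

\begin{lemma}\label{lem:clifford}
For the octonionic Hopf connection, $|S(X,Y,U,V)|\le|L^\perp|\,v$, where $L^\perp$ is the component of $L(X,Y)$ orthogonal to $U$ and $V$.
\end{lemma}
\begin{proof}
It suffices to work on the unit sphere $S^{15}$, with $U,V$ orthonormal and $|X|=1$. For any vertical $Z$, define a skew map $J_Z$ by $\langle J_ZX,Y\rangle=\langle L(X,Y),Z\rangle$. The fourth line of \eqref{eq:blocks}, with $u=1$ and constant curvature one, gives
\[
S(X,Y,Z,Z')=\langle X,Y\rangle\langle Z,Z'\rangle-\langle J_{Z'}X,J_ZY\rangle.
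\]
Taking $Z=Z'$ shows that $J_U$ and $J_V$ are isometries. Taking $X=Y$ shows that $Z\mapsto J_ZX$ is an isometry of the seven-dimensional vertical space onto $X^\perp$. The unit vector $J_UJ_VX$ is orthogonal to $X$, $J_UX$ and $J_VX$. It therefore equals $J_ZX$ for a unit $Z\perp U,V$. Thus $S(X,Y,U,V)=\langle J_UJ_VX,Y\rangle=\langle L(X,Y),Z\rangle$.
\end{proof}

\begin{proposition}\label{prop:spindle}
For all large $R$, the metric $g^*$ is smooth and positive, and is joined to $g_0$ by a path of positive metrics. In the group case, $G$ is positive on every plane orthogonal to the star orbits, and the path is invariant under $S^3$ and its centralizer in $O(W)$.
\end{proposition}
\begin{proof}
For two vectors $\widehat X=x\partial_t+X'$ and $\widehat Y=y\partial_t+Y'$, put $a_1=|xY'-yX'|$ and $a_2=|X'\wedge Y'|$, measured with $g_F$. Then
\[
\K_{g_F}=-\frac{F''}Fa_1^2+\frac{1-F'^2}{F^2}a_2^2.
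\]
In both cases we prove the bound
\begin{equation}\label{eq:bound}
\begin{split}
\K\ge{}&\Bigl(-\frac{F''}F-\Lambda^2F^2\Bigl(\frac{(\psi'')_-}2+\frac{3\psi'^2}{4\varrho}\Bigr)\Bigr)a_1^2\\
&+\Bigl(\frac{1-F'^2}{F^2}-\Lambda^2F(\psi'F')_-\Bigr)a_2^2+\Bigl(\varrho^3-\frac{\psi'^2}4\Bigr)v^2.
\end{split}
\end{equation}
The Hessian of $\varrho$ has eigenvalue $\psi''$ radially and $\psi'F'/F$ in the other directions. Write $\Xi=\partial_t\otimes(xV-yU)+\Xi'$, and note that $D_\varrho=\psi'(xV-yU)$.

\emph{The group case.} A vector orthogonal to the star orbit has the form $\widehat X+\varrho U$. Here $U$ depends linearly on $X'$, and $|U|\le\Lambda F|X'|$. Hence $|xV-yU|\le\Lambda Fa_1$. Choosing $X'\perp Y'$ also gives $|\Xi'|^2\le2\Lambda^2F^2a_2^2$. Formula \eqref{eq:Kw}, with base $g_F$ and $L=0$, now gives \eqref{eq:bound}.

\emph{The octonionic case.} Put $w=w_0+\varrho$, $\widehat X=X+w_0U$ and $\widehat Y=Y+w_0V$. Then $\K_{g_F}=\K_{w_0}$, and we estimate $\K=\K_w$. We have $\mathcal T=0$ because $L(\partial_t,\cdot)=0$. Let $L^\parallel$ be the component of $L(X,Y)+\frac12D_{w_0}$ in the span of $U,V$. Its other component is $L^\perp$. Using $w^3-w_0^3=\varrho^3+3\varrho ww_0$, we obtain
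\begin{align*}
\K_w-\K_{w_0}={}&\tfrac12(\Hess\varrho\otimes\s)(\Xi,\Xi)+\Bigl(\varrho^3-\frac{\psi'^2}4+\frac{\psi'F'}{F^3}\Bigr)v^2\\
&+3\varrho\Bigl(ww_0v^2+2S+\frac{|L^\perp|^2}{ww_0}\Bigr)
+3\Bigl(\frac{|L^\parallel|^2}{w_0}-\frac{|L^\parallel+\frac12D_\varrho|^2}{w_0+\varrho}\Bigr).
\end{align*}
The third term is nonnegative by Lemma~\ref{lem:clifford}. The fourth is at least $-3|D_\varrho|^2/(4\varrho)$ by Cauchy--Schwarz. Finally,
\[
|xV-yU|\le Fa_1,\qquad F^{-2}|\Xi'|^2+F^{-4}v^2\le a_2^2.
\]
These inequalities give \eqref{eq:bound}.

\emph{Positivity and the poles.} By \eqref{eq:profile}, all three coefficients in \eqref{eq:bound} have a positive lower bound when $R$ is large. In the group case we conclude by O'Neill's formula.

In the octonionic case, the inverse metric is $g_F^{-1}+\varrho\,\s^{-1}$. In Cartesian coordinates $y$ about a pole, $\s^{-1}=|y|^2\Pi_y-y\otimes y$, where $\Pi_y$ is the projection onto the octonionic line through $y$. The entries of $|y|^2\Pi_y$ are quadratic polynomials. So $g^*$ is smooth at the poles and agrees there with $g_F$. The lower bound extends to the poles by continuity.

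\emph{The path.} First scale $\psi$ to zero; this preserves \eqref{eq:profile}. Then decrease the constant $\varrho$ to zero; the bound \eqref{eq:bound} persists, and the metric tends smoothly to $g_F$. Finally join $g_F$ to $g_0$. Every step has the stated invariance.
\end{proof}

\subsection{Inserting the twists}
\begin{theorem}\label{thm:twist}
Let $W$ be an orthogonal representation of $S^3$.
\begin{enumerate}
\item[(a)] Let $\beta:W\to S^3$ be smooth, equal to $1$ near $0$ and $\infty$, and satisfy $\beta(qy)=q\beta(y)q^{-1}$. Let $\Gamma$ be generated by $S^3$ and a compact connected subgroup of $O(W)$ that commutes with $S^3$ and preserves $\beta$. Then $\varphi(y)=\beta(y)\cdot y$ is $\Gamma$-positive.
\item[(b)] For every smooth invariant $c:S(W)\to S^3$, the sphere $\Sigma_c$ has a positive metric.
\item[(c)] For $\theta\in\pi_9B\SO(8)$, the sphere $\Sigma(\theta)$ has a positive metric. For $\theta\in\pi_{8+j}B\SO(8)$ with $j\ge2$, it equals $\Sigma(E)$ for a positive bundle $E$.
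\end{enumerate}
\end{theorem}
Part (b) is contained in \cite[Theorem A]{LLY}; we include the short proof.
\begin{proof}
All changes take place over the slab $1/2\le t\le1$. There the base metric is independent of $A$, has $\sec\ge1$, and satisfies $\Hess\psi\ge\frac12Ah$. In each part we first fix a compact family of connections over the slab. We then choose $A$ by Corollary~\ref{cor:small}, the profiles by Lemma~\ref{lem:profile}, and finally $R$. In the octonionic case the corollary is applied to $F^{-2}+\psi$, whose first summand is fixed on the slab. Positivity over the slab follows from that corollary, and elsewhere from Proposition~\ref{prop:spindle}.

(a) Identify $W\cup\{\infty\}$ radially with the sphere of $g_F$, so that $\beta=1$ outside the interior of the slab. The bundle automorphism $\Phi(y,e)=(y,\beta(y)^{-1}e)$ commutes with the star action and induces $\varphi$ on the quotient. Join the product connection $\omega$ to $\Phi^*\omega$ by a straight line. These connections are star-invariant and equal $\omega$ outside the slab.

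By O'Neill's formula, the quotient metrics form a path of positive metrics from $g^*$ to $\varphi^*g^*$. They are $\Gamma$-invariant: $S^3$ acts through right multiplication on the fiber, and the commuting subgroup acts on the base. Append the path of Proposition~\ref{prop:spindle} and its pullback by $\varphi$.

(b) Cut the product bundle at $t=1$ and reglue by $(y,e)\mapsto(y,e\,c(y)^{-1})$. This fiberwise isometry commutes with the star action, and the quotient is $\Sigma_c$. Over the slab, use a cutoff in $t$ to pass from the product connection to its pullback. This is a star-invariant $\SO(4)$-connection, so O'Neill's formula applies again.

(c) Identify $\R^j$ with $\R^{j-1}\times(1/2,1)$. Choose a metric connection on $\gamma_\theta$ that is the Hopf connection outside a compact set. For each $p\in\R^{j-1}$, replace the slab in $(S^{16},g^*)$ by the part of $S(\gamma_\theta)$ over $p$, with metric $g_{w_0+\varrho}$. This gives a fiberwise positive metric on the bundle $S(\gamma_\theta)'$ of Section~\ref{sec:families}. For $j=1$ we are done. For $j\ge2$ the metric equals $g^*$ when $|p|$ is large. Deform it to $g_0$ as $|p|$ increases further, and apply \eqref{eq:close}.
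\end{proof}

\section{Necks and the proofs of the main theorems}\label{sec:neck}
\subsection{From a path to a neck}
\begin{lemma}\label{lem:neck}
Let $h_s$, $0\le s\le1$, range over a compact smooth family of paths of positive metrics on $S^m$. There is $\delta>0$ such that, for all sufficiently small $b>0$ and all $0<\tau_1\le1/3$, the metric
\[
d\tau^2+f(\tau)^2h_{s(\tau)},\qquad f=2b\sqrt{\tau_1\tau},\qquad s(\tau)=1+\delta\log(\tau/\tau_1),
\]
has $\sec\ge1$ on $\tau_1e^{-1/\delta}\le\tau\le\tau_1$.
\end{lemma}
\begin{proof}
Let $\sec(h_s)\ge\kappa_0>0$. The slices have shape operator $\mathcal S=(I+\delta h_s^{-1}\dot h_s)/(2\tau)$. The radial curvature operator is
\[
-\mathcal S'-\mathcal S^2=\tau^{-2}\bigl(\tfrac14I+O(\delta)\bigr).
\]
By the Gauss equation, tangential planes have curvature at least $\kappa_0f^{-2}-C\tau^{-2}$. By the Codazzi equation, the cross terms are bounded by $C\delta/(\tau f)$. Here $C$ depends only on the family.

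A decomposable bivector has the form $\partial_\tau\wedge Z+\xi$, with $\xi$ tangential and decomposable. After enlarging $C$, its curvature numerator is at least
\[
\frac{\frac14-C\delta}{\tau^2}|Z|^2+\Bigl(\frac{\kappa_0-C\delta}{f^2}-\frac C{\tau^2}\Bigr)|\xi|^2.
\]
Choose $C\delta\le\min(1/8,\kappa_0/2)$. Since $f/\tau\le2be^{1/(2\delta)}$, both coefficients are at least $1/(8\tau^2)\ge1$ when $b$ is small.
\end{proof}

\begin{theorem}\label{thm:neck}
If $E\to\R^k$ is a positive $S^m$-bundle, then $\Sigma(E)\in\Theta^+_{k+m}$. Every element of $\Theta_n^+$ has metrics as in Theorem~\ref{thm:diam}.
\end{theorem}
\begin{proof}
Choose a connection on $E$ that is the product connection outside a compact set. Use parallel transport to trivialize $E$ along the lines $\{p\}\times\R$. We obtain paths $h_{p,s}$, constant near their ends, from $g_0$ to $\varphi_p^*g_0$, where $\varphi_p$ is the holonomy. For large $p$ they are constant. Apply Lemma~\ref{lem:neck} to this family.

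Extend $f$ in both directions as a solution of $f''=-\chi f$. Here $\chi\ge1$ changes from $1/(4\tau^2)$ to $1$ on very short intervals. The extension reaches zero on both sides, with slopes of absolute value less than one if $b$ is small.

Near each zero, take the minimum of $f$ and a translate of $\sin\tau$ that vanishes slightly further inside. At the resulting corner, $f''+f$ is a negative point mass. Replace that mass by a smooth nonpositive bump with the same integrals against $\sin$ and $\cos$. This smooths $f$ and changes it only near the corner.

Now $f''+f\le0$, and $f$ closes smoothly at both ends. The function $f^2+f'^2$ equals one at the ends, decreases up to the maximum of $f$, and then increases. So $f^2+f'^2\le1$, and $g_f=d\tau^2+f^2g_0$ has $\sec\ge1$. Attach the two ends of $g_f$ to the neck, using $\varphi_p$ on the right. We obtain a fiberwise metric with $\sec\ge1$ on $E'$.

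If $k\ge2$, this metric equals $g_f$ for large $p$. Deform it to $g_0$ as $|p|$ increases further. Then $E'$ is positive, and the first assertion follows from \eqref{eq:close} by induction.

If $k=1$, we have a metric on $\Sigma(E)$. Keep $\delta,b$ fixed and let $\tau_1\to0$, with the roundings shrinking as well. The neck and the left end shrink to a point. Since $f(\tau_1)\to0$ and $f'(\tau_1)=b$, the remaining profile converges to $b\sin\tau$ on $[0,\pi]$. This is the stated limit.
\end{proof}

\subsection{Proofs of the main theorems}
By Theorem~\ref{thm:neck} and Proposition~\ref{prop:obstruction}, $\Theta_n^+\subset\ker\alpha$.

\begin{proof}[Proof of Theorem~\ref{thm:kervaire}]
Proposition~\ref{prop:kerv} and Theorems~\ref{thm:twist}(c) and~\ref{thm:neck} place $\Sigma_K^{17}$ and $\Sigma_K^{21}$ in $\Theta^+_{17}$ and $\Theta^+_{21}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
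Proposition~\ref{prop:obstruction} treats nonzero index. The group $\Theta_n$ is trivial for $n=5,6,12$. The cases $n=7,8,9,10,13$ are proved in \cite{HLY,GG1,CDNZ,CDN}.

For $n=14$, Proposition~\ref{prop:kappa} and Theorems~\ref{thm:twist}(a) and~\ref{thm:neck} give $\Theta_{14}^+=\Theta_{14}$.

For $n=16$, the sphere $\Sigma(\eta^*TS^8)$, where $\eta^*TS^8$ is the pullback by $\eta$, is exotic by Proposition~\ref{prop:bracket}. It has a positive metric by Theorem~\ref{thm:twist}(c).

For $n=17$, the subgroup $\Theta_{17}^+$ contains $bP_{18}$. Its image under $\p$ contains $\eta\eta^*$ by Proposition~\ref{prop:bracket}. The image also contains $\nu\kappa$, by Corollary~\ref{cor:J} applied to the exotic fourteen-sphere and a generator of $\pi_3\SO(14)$. By (T2), $|\Theta_{17}^+|\ge8=|\ker\alpha|$.

For $n=18$, Proposition~\ref{prop:bracket} gives an element of $\Theta_{18}^+$ whose order is divisible by eight. Again $|\ker\alpha|=8$.
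\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diam}]
By Theorem~\ref{thm:neck} and the preceding proofs, it remains to show that $\Theta_n^+=\ker\alpha$ for $n=7,8,9$.

The group $\Theta_7$ is generated by the twist $y\mapsto\beta(y)^{-1}y\beta(y)$ of $S(\Imag\Hh\oplus\Hh)$, where $\beta$ is the equivariant Blakers--Massey map \cite{DPR}. This map equals $1$ at the two fixed points $(0,\pm1)$. An equivariant homotopy makes it equal to $1$ near them. So Theorem~\ref{thm:twist}(a) applies.

That theorem also applies to the eight-dimensional twist of Section~\ref{sec:kappa}, and to the twist defining $\Sigma_K^9$ in \cite[Theorem 3.1 and Lemma 3.3]{CDNZ}. Corollary~\ref{cor:J} adds an element of $\Theta_9^+$ with normal invariant $\eta\epsilon\ne0$. Hence $|\Theta_9^+|\ge4=|\ker\alpha|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
The group $\pi_n^s$ has $p$-torsion only if $p\le(n+3)/2$. So a sphere as in the statement lies in $bP_{n+1}$ and has odd order. It is standard unless $n=4m-1$. The case $n=7$ was just treated. For $m\ge3$, Proposition~\ref{prop:sylow} shows that the sphere is a multiple $i\Sigma_c=\Sigma_{c^i}$. Theorem~\ref{thm:twist}(b) gives the metric.

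For the last assertion, Zsigmondy's theorem \cite{Zsigmondy} gives a prime $p$ modulo which $2$ has order $2m-1$. This prime divides $2^{2m-1}-1$, and hence $|bP_{4m}|$. It is odd and congruent to $1$ modulo $2m-1$. Therefore $p\ge4m-1>2m+1$.
\end{proof}

\end{document}
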